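\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dets}{\det\nolimits_*}
\newcommand{\tn}[1]{\|#1\|_{\R/\Z}}
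\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Littlewood polynomials: holes near the unit circle]{Holes and local density
of roots of Littlewood polynomials at almost exponential scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The roots of all polynomials of degree $n$ with coefficients $\pm1$ form a ring
along the unit circle, with holes at roots of unity. We prove that the ring has
no other holes down to the scale $\exp(-n/\log^{10}n)$. Outside explicit
neighborhoods of the roots of unity, the proportion of polynomials with a root in
a disc of this radius is asymptotic to the Gaussian prediction. The scale is
optimal up to the power of the logarithm. We also show that the hole at a root of
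unity of fixed order $q\ge3$, measured by the density of roots, has radius
$n^{-1-\varphi(q)/4+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Consider the random polynomial
\[
f(z):=\sum_{k=0}^n\xi_kz^k
\]
with i.i.d.\ real coefficients. When $\xi_0$ is uniform on $\{\pm1\}$, $f$ is a
random \emph{Littlewood} polynomial. We write $\cZ_n$ for the set of all roots of
all Littlewood polynomials of degree $n$. For large $K$, most roots of $f$ lie in
\[
\cA_K:=\{z\in\C:\ |\log|z||\le K/n\},
\]
see \cite{SV,IZ}. For Gaussian coefficients, the mean number of roots per unit
area at a point $z\in\cA_K$ away from the real axis is asymptotic to
$\pi^{-1}n^2V(n\log|z|)$, where
\[
V(\rho):=\frac1{4\rho^2}-\frac1{4\sinh^2\rho},\qquad V(0):=\frac1{12}.
\]

This formula does not see the arithmetic of $z$, but plots of $\cZ_n$ show holes
at the roots of unity \cite{BCD}. Borwein and Pinner \cite{BP} studied how well a
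fixed algebraic number is approximated by roots of polynomials with coefficients
$0,\pm1$, and found that the approximation tends to be worst at roots of unity.
Bousch \cite{Bou} proved that $\bigcup_n\cZ_n$ is dense in a neighborhood of the
unit circle. This leaves the following question.
\emph{Where are the holes of $\cZ_n$ near the unit circle, how large are they,
and how finely do the roots fill the rest of the annulus?}
There are exponentially many roots, so one hopes for an answer at exponentially
small scales. The uniform comparisons with the Gaussian model in \cite{CN,MY1}
stop at polynomial scales.

We answer the question up to logarithmic factors in the exponent. Put
\[
\delta_n:=\exp(-n/\log^{10}n),
\]
and let $\varphi$ be Euler's function.

\begin{definition}[Smooth points]\label{def:smooth}
Let $0<\eps<1/4$. A point $z$ is \emph{$\eps$-smooth} if
$|\Im z|\ge n^{-1+\eps}$ and $|z-\omega|\ge r_q$ for every root of unity $\omega$
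of order $q\le n$, where
\[
r_q:=\begin{cases}
n^{-1-(1/4-\eps)\varphi(q)},& q\le\log n,\\
n^{-1}e^{-\varphi(q)},& q>\log n.
\end{cases}
\]
\end{definition}

The points that are not $\eps$-smooth make up a fraction $O(n^{-1+\eps})$ of the
area of $\cA_K$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\xi_0$ be bounded, with mean zero and variance one. Fix $K\ge1$ and
$0<\eps<1/4$. Uniformly over $\eps$-smooth $z\in\cA_K$ and
$\delta_n\le\delta\le n^{-2}$,
\[
\bP\big(f\text{ has a root in }\bD(z,\delta)\big)
=\big(V(n\log|z|)+o(1)\big)\,n^2\delta^2 .
\]
\end{theorem}

Since $V>0$, this locates the holes.

\begin{corollary}\label{cor:holes}
For $n\ge n_0(K,\eps)$, every $\eps$-smooth $z\in\cA_K$ satisfies
$\dist(z,\cZ_n)\le\exp(-n/\log^{10}n)$.
\end{corollary}

The constant $1/4$ in Definition \ref{def:smooth} is sharp, by the following
elementary converse.

\begin{proposition}\label{prop:hole}
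Let $\xi_0$ be bounded and integer-valued, with mean zero. Fix $\eps>0$ and a
root of unity $\omega$ of order $q\ge3$. For all large $n$,
\[
\bP\big(f(\omega)\ne0\text{ and $f$ has a root in }
\bD(\omega,n^{-1-\varphi(q)/4-\eps})\big)\le\exp\big(-n^{\eps/\varphi(q)}\big).
\]
If $\gcd(n+1,2q)=1$, then no Littlewood polynomial of degree $n$ vanishes at
$\omega$.
\end{proposition}

Thus the density of roots changes from negligible to Gaussian at distance
$n^{-1-\varphi(q)/4+o(1)}$ from $\omega$, at least for these degrees.

We also obtain a local limit theorem for the value of $f$. Write
$\mu_i(\rho):=\int_0^1t^ie^{2\rho t}\,dt$.

\begin{theorem}\label{thm:llt}
Under the assumptions of Theorem \ref{thm:main}, uniformly over $\eps$-smooth
$z\in\cA_K$, $|a|\le K\sqrt n$ and $\delta_n\le\eta\le1$,
\[
\bP(|f(z)-a|\le\eta)=(1+o(1))\,\frac{\eta^2}{n\mu_0}
\exp\Big(-\frac{|a|^2}{n\mu_0}\Big),\qquad \mu_0=\mu_0(n\log|z|).
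\]
\end{theorem}

\begin{remark}
For Littlewood polynomials every nonempty event has probability at least
$2^{-n-1}$, so both theorems fail at scale $2^{-n}$. Hence only the factor
$\log^{10}n$ in $\delta_n$ can be improved. We do not know whether it can be
replaced by a constant, and we do not claim that $r_q$ is sharp for $q>\log n$.
\end{remark}

\begin{remark}
Let $z$ be a fixed point of the unit circle such that $|z-\omega|\ge cq^{-C}$ for
all $q$ and all roots of unity $\omega$ of order $q$. Then $z$ is $\eps$-smooth
for all large $n$. This covers almost every $z$ and, by Baker's theorem, every
algebraic $z$ that is not a root of unity.
\end{remark}

\subsection{Heuristics and proof method}
On a disc of radius $\delta\le n^{-2}$ the polynomial is nearly affine, so it has
a root there roughly when $|f(z)|\le\delta|f'(z)|$. To compute the probability of
this event we must integrate the characteristic function of $f(z)$ over
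frequencies $w$ up to about $1/\delta$. The characteristic function is large only
when the sequence $\Re(wz^k)$ is close to a sequence of integers.

The usual approach treats one frequency at a time. The arithmetic method of
Konyagin \cite{Kon} for geometric progressions leads to bounds of the shape
$\exp(-n/\log|w|)$, up to logarithms. Such bounds can be integrated only up to
$\log|w|\approx\sqrt n$.

We treat all the integer sequences at once. Their total contribution is the theta
series of a lattice. By the reverse Minkowski theorem of Regev and
Stephens-Davidowitz \cite{RS}, this series is small unless the lattice has an
unusually dense sublattice. The dual lattice consists of integer polynomials, and
multiplication by $x$ acts on it almost isometrically. We use this symmetry to
show that an extremal sublattice must come from the multiples of one polynomial
$Q$. Dobrowolski's theorem \cite{Dob} then forces the nonzero roots of $Q$ to be
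roots of unity. This is why no other points carry large holes.

\subsection{Structure of the paper}
The proof has three steps.
\begin{enumerate}
\item In Section \ref{sec:reduction} we deduce both theorems from a local limit
theorem for $(f(z),f'(z))$, Proposition \ref{prop:local}, and state the Fourier
estimate and the lattice estimate behind it.
\item The lattice estimate, Proposition \ref{prop:lattice}, is the main new
ingredient. It is proved in Section \ref{sec:lattice} with the tools of Section
\ref{sec:lemmas}.
\item In Sections \ref{sec:fourier} and \ref{sec:local} we pass from the lattice
estimate to the Fourier estimate, and then to Proposition \ref{prop:local}.
\end{enumerate}
Section \ref{sec:ext} treats coefficients with nonzero mean. The appendices
contain a bound for Toeplitz determinants and the proof of Proposition
\ref{prop:hole}.

\subsection{Background}
Universality of the root density at scale $1/n$ is due to Tao and Vu \cite{TV}.
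At finer scales, Konyagin and Schlag \cite{KS} combined linear approximation with
the removal of points close to roots of unity. Cook and Nguyen \cite{CN} proved a
local limit theorem at any fixed number of smooth points of the circle, at scales
$n^{-C}$. Cook, Nguyen, Yakir and Zeitouni \cite{CNYZ} used it, together with a
linear prediction of roots, to prove universality of the Poisson law for the
roots closest to the circle. Michelen and Yakir \cite{MY1} extended the
comparison to $\cA_K$. Our passage from roots to $(f(z),f'(z))$, and the term
``smooth'', are taken from these works. They treat several points jointly,
whereas we treat one.

The closest earlier work on the scale in Theorem \ref{thm:llt} is that of Drogin
and Hern\'andez \cite{DH} on random walks by planar isometries, of which
$\sum\pm z^k$ with $|z|=1$ is a special case. They reach super-polynomially small
scales for Diophantine angles, and stretched exponential scales under further
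hypotheses. We know of no earlier local limit theorem for this sum below the
scale $\exp(-C\sqrt n)$.

For polynomials with coefficients $0,\pm1$ that do not vanish at a root of unity
of fixed order $q\ge3$, the closest possible root is at distance of order
$n^{-1-\varphi(q)/2}$ from it \cite{BP}. The radius $n^{-1-\varphi(q)/4}$ is
larger because it concerns typical rather than extremal polynomials. The fractal
part of $\cZ_n$, away from the circle, is studied in \cite{MY2}.

\subsection*{Notation}
Throughout, $n$ is large in terms of $K$, $\eps$ and the law of $\xi_0$. The
positive constants $c,C$ and those implied by $O(\cdot)$ and $\ll$ may depend on
these data, except in Sections \ref{sec:lemmas} and \ref{sec:lattice}, where they
are absolute. We identify $\C$ with $\R^2$ and a polynomial with its vector of
coefficients. The Euclidean and $\ell^1$ norms are $\|\cdot\|$ and $\|\cdot\|_1$,
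and $\tn t$ is the distance from $t$ to $\Z$. We put $e(t)=e^{2\pi it}$, and
$\bD(z,\delta)$ is the open disc with center $z$ and radius $\delta$.

\section{Reduction to a lattice problem}\label{sec:reduction}

Until the end of Section \ref{sec:local}, $z\in\cA_K$ is $\eps$-smooth. Set
\[
X:=f(z),\qquad Y:=n^{-3/2}zf'(z).
\]
For an interval $I\subset\{0,\dots,n\}$, let $X_I$ and $Y_I$ be the same sums
restricted to $k\in I$.

\subsection{Linear approximation}
Let $p_\rho$ be the density on $\C^2$ of the centered, circularly symmetric
complex Gaussian vector with covariance matrix $(\mu_{i+j}(\rho))_{i,j=0,1}$.

\begin{proposition}[Local limit]\label{prop:local}
Let $z$, $a\in\C$ and $\eta\in[\delta_n,1]$ depend on $n$. Suppose that
$n\log|z|\to\rho$ and $a/\sqrt n\to a_0\in\C$ along a sequence of degrees. Let
$\cM_n$ be $n\eta^{-2}$ times the law of $((X-a)/\eta,Y)$. Then, along that
sequence:
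\begin{enumerate}
\item[(a)] $\cM_n$ converges vaguely to $p_\rho(a_0,y)\,du\,dy$;
\item[(b)] $\cM_n\{(u,y):|u|\le|y|+1,\ |y|>M\}\ll e^{-cM^2}$ for all integers
$M\ge1$.
\end{enumerate}
\end{proposition}

We first show how this implies the main results.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:llt}]
By compactness it suffices to work along sequences as in Proposition
\ref{prop:local}. Parts (a) and (b) give
\[
\cM_n\{|u|\le1\}\to\pi\int p_\rho(a_0,y)\,dy=\mu_0^{-1}e^{-|a_0|^2/\mu_0},
\]
which is Theorem \ref{thm:llt}.

For Theorem \ref{thm:main} take $a=0$ and $\eta=\delta n^{3/2}/|z|$, so that
$\delta|f'(z)|=\eta|Y|$. The coefficients are bounded, so $|f''|\ll n^3$ on
$\bD(z,\delta)$. Hence
\[
|f(z+v)-f(z)-vf'(z)|\ll n^3\delta^2\ll\eta n^{-1/2}\qquad(|v|\le\delta).
\]
By Rouch\'e's theorem and the triangle inequality,
\begin{equation}\label{eq:sandwich}
\{|X|/\eta<|Y|-Cn^{-1/2}\}\subset\{f\text{ has a root in }\bD(z,\delta)\}
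\subset\{|X|/\eta\le|Y|+Cn^{-1/2}\}.
\end{equation}
The limit in (a) gives no mass to $\{|u|=|y|\}$. So (a) and (b) show that the
middle event has probability
\[
\frac{\eta^2}n\Big(\pi\int|y|^2p_\rho(0,y)\,dy+o(1)\Big).
\]
With $\tau=\mu_2-\mu_1^2/\mu_0$ we have
$p_\rho(0,y)=(\pi^2\mu_0\tau)^{-1}e^{-|y|^2/\tau}$. The main term in the
parentheses is therefore $\tau/\mu_0=\frac14(\log\mu_0)''(\rho)$. This equals
$V(\rho)$, because $\mu_0(\rho)=e^\rho\sinh(\rho)/\rho$. Finally,
$\eta^2/n=(1+o(1))n^2\delta^2$.
\end{proof}

\subsection{The Fourier estimate and the lattice}
Put
\[
m:=\lfloor n/\log^3n\rfloor,\qquad T:=\delta_n^{-3}.
\]
We often use that $1/2\le|z|^k\le2$ for $0\le k\le2m$. Let
\[
\Psi_I(w,w'):=\bE\,e\big(\Re(wX_I+w'Y_I)\big).
\]

\begin{proposition}[Fourier estimate]\label{prop:fourier}
Fix $L>0$. If $|I|\ge n/2$, $|w'|\le L$ and $M\ge0$, then
\[
\int_{M/\sqrt n\le|w|\le T^{1/2}}|\Psi_I(w,w')|\,dw
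\ll_L\frac1n\big(e^{-cM^2}+e^{-c\log^3n}\big).
\]
\end{proposition}

Let $\cP_j\cong\Z^j$ be the group of integer polynomials of degree less than $j$.
On $\R[x]$ consider the Euclidean norm given by
\[
\|P\|_*^2:=\|P\|^2+T^2|P(z)|^2 .
\]
For a sublattice $U\subset\cP_j$ of any rank, $\det U$ and $\dets U$ denote its
covolume in its real span for the norms $\|\cdot\|$ and $\|\cdot\|_*$. The zero
lattice has covolume $1$.

\begin{proposition}[Lattice estimate]\label{prop:lattice}
There is an absolute constant $\Delta\ge1$ such that every sublattice
$U\subset\cP_m$ satisfies
\[
\dets U\ge\Delta^{-(m-\rk U)}\dets\cP_m .
\]
\end{proposition}

\section{Some supporting lemmas}\label{sec:lemmas}

\subsection{Lattices}
Let $\Lambda$ be a Euclidean lattice. A sublattice $U$ is \emph{primitive} if
$\Lambda/U$ is torsion-free. In that case $\Lambda/U$, with the quotient norm, is
a lattice of covolume $\det\Lambda/\det U$. Its dual is the annihilator of $U$ in
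the dual of $\Lambda$. If $U,U'$ are sublattices and $U'$ is primitive, then
\begin{equation}\label{eq:submod}
\det(U+U')\,\det(U\cap U')\le\det U\,\det U'.
\end{equation}
Indeed, the isomorphism $U/(U\cap U')\to(U+U')/U'$ does not increase norms. This
inequality, and its use to compare extremal sublattices, go back to Stuhler
\cite{Stu} and Grayson \cite{Gra}.

\begin{theorem}[Reverse Minkowski theorem \cite{RS}]\label{thm:RM}
Let $\Lambda$ be a Euclidean lattice of rank $m$ all of whose sublattices have
covolume at least $1$. Then, with $t=10(\log m+2)$,
\[
\sum_{v\in\Lambda}e^{-\pi t^2\|v\|^2}\le\frac32 .
\]
\end{theorem}

\subsection{Multiples of a polynomial}
The next lemma is the standard linear analogue of the characterization of
arithmetic progressions by small sumsets; compare \cite{BSZ}.

\begin{lemma}\label{lem:progression}
Let $W\subset\Q[x]$ be a subspace of finite dimension $s\ge1$. Then
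$\dim(W+xW)\ge s+1$. If equality holds, then $W$ is spanned by
$Q,xQ,\dots,x^{s-1}Q$ for some polynomial $Q$.
\end{lemma}

\begin{proof}
The inequality follows by considering an element of largest degree. For the
second statement we induct on $s$, the case $s=1$ being trivial. The space
$W'=\{P\in W:xP\in W\}$ has dimension $\dim(W\cap xW)=s-1$. The space
$W'+xW'\subset W$ has dimension at least $s$, so it equals $W$. Now apply the
induction hypothesis to $W'$.
\end{proof}

Let $\mathsf M(Q)=\exp\int_0^1\log|Q(e(t))|\,dt$ be the Mahler measure. For every
monic $R$ we have $\|QR\|\ge\mathsf M(QR)\ge\mathsf M(Q)$. Applying Gram--Schmidt
to $Q,xQ,\dots,x^{s-1}Q$ therefore gives
\begin{equation}\label{eq:mahler}
\det(Q\cP_s)\ge\mathsf M(Q)^s .
\end{equation}
We use Dobrowolski's theorem in the following weak form.

\begin{theorem}[\cite{Dob}]\label{thm:dob}
Let $Q\in\Z[x]$ be irreducible, of degree at most $n$, where $n\ge3$. If neither
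$Q$ nor $-Q$ is $x$ or a cyclotomic polynomial, then
$\log\mathsf M(Q)\ge c/\log^3n$.
\end{theorem}

When $\mathsf M(Q)=1$ the bound \eqref{eq:mahler} is trivial. We then use the
following lemma, proved in Appendix \ref{app:toeplitz}.

\begin{lemma}\label{lem:toeplitz}
Let $Q$ be a product of cyclotomic polynomials, of degree $d\ge1$, and let $J$ be
the largest multiplicity of a root of $Q$.
\begin{enumerate}
\item[(a)] If $s\ge4d^3$, then $\det(Q\cP_s)^2\ge\big(s/(12d^3)\big)^d$.
\item[(b)] If $\ell$ is an integer with $1\le\ell\le sJ^2/(2d^2)$, then
$\det(Q\cP_s)^2\ge\big(J^4/(4d^2\ell)\big)^\ell$.
\end{enumerate}
\end{lemma}

\section{Proof of Proposition \ref{prop:lattice}}\label{sec:lattice}

For a sublattice $U$, consider the map $P\mapsto P(z)\in\R^2$ on the real span of
$U$, equipped with $\|\cdot\|$. Let $\tau_1(U)\ge\tau_2(U)\ge0$ be its singular
values, padded with zeros if $\rk U<2$. Then
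\begin{equation}\label{eq:singular}
(\dets U)^2=(\det U)^2\big(1+T^2\tau_1(U)^2\big)\big(1+T^2\tau_2(U)^2\big).
\end{equation}
In particular $\dets U\ge\det U\ge1$. Multiplication by $x$ preserves $\det U$
and multiplies both singular values by $|z|$, so
\begin{equation}\label{eq:shift}
|\log\dets(xU)-\log\dets U|\le2K/n .
\end{equation}
For $U=\cP_j$ with $j\le m$ we have
$\tau_1^2+\tau_2^2=\sum_{k<j}|z|^{2k}\le2m$. Hence
\[
\log\dets\cP_j\le H:=\log(1+T^2m)\le7n/\log^{10}n .
\]

\subsection{Extremal sublattices}
Let $\kappa\ge1$ be an absolute constant, to be chosen at the end. For $j\le m$
put
\[
\kappa_j:=\kappa+5Kj/n\in[\kappa,\kappa+1],\qquad
g_j(U):=\log\dets U-\kappa_j\rk U .
\]
The covolumes of sublattices of $\cP_j$ form a discrete set, so $g_j$ attains its
minimum over these sublattices. Let $U_j$ be a minimizer. It is primitive, since
passing to the saturation would otherwise lower $g_j$. Put $h_j:=j-\rk U_j$.
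Comparing $U_j$ with $\cP_j$ gives
\begin{equation}\label{eq:budget}
\log\dets U_j+\kappa h_j\le H .
\end{equation}
In particular $h_j\le H$.

If $h_m=0$, then $\cP_m$ minimizes $g_m$, and the proposition holds with
$\Delta=e^{\kappa+1}$. We assume $h_m\ge1$ and derive a contradiction.

\begin{claim}\label{claim:nested}
For $j<m$ we have $U_j+xU_j\subset U_{j+1}$.
\end{claim}

\begin{proof}
Let $U$ be $U_j$ or $xU_j$, and let $U'=U_{j+1}$. By \eqref{eq:shift} and the
minimality of $U_j$, every sublattice $W\subset U$ satisfies
$g_j(W)\ge g_j(U)-4K/n$. Suppose that $U\not\subset U'$. Since $U'$ is primitive,
$\rk(U\cap U')\le\rk U-1$, and so
\[
g_{j+1}(U\cap U')-g_{j+1}(U)\ge-4K/n+(\kappa_{j+1}-\kappa_j)>0 .
\]
Now \eqref{eq:submod} gives $g_{j+1}(U+U')<g_{j+1}(U')$, contrary to the choice
of $U'$.
\end{proof}

\begin{claim}\label{claim:Q}
There are integers $1\le h\le H$ and $m/3\le s\le m-h$, and a polynomial $Q$ of
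degree at most $h$, such that $Q$ is a power of $x$ times a product of cyclotomic
polynomials (possibly empty), and
\begin{equation}\label{eq:small}
\dets(Q\cP_s)\le e^{-\kappa h}(1+T^2m).
\end{equation}
\end{claim}

\begin{proof}
For $m/2\le j\le m$ we have $\rk U_j\ge m/3$. By Claim \ref{claim:nested} and
Lemma \ref{lem:progression}, the sequence $h_j$ is non-increasing in this range.
Its values lie in $[1,H]$, and $H=o(m)$. So $h_j=h_{j+1}$ for some $j$ with
$m/2\le j<m$. Put $h=h_j$ and $s=j-h$.

The lattice $U_j+xU_j$ has rank at most $\rk U_{j+1}=s+1$. By Lemma
\ref{lem:progression}, Gauss's lemma and the primitivity of $U_j$, we have
$U_j=Q\cP_s$ for some $Q\in\Z[x]$ with coprime coefficients and positive leading
coefficient. Since $U_j\subset\cP_j$, the degree of $Q$ is at most $h$. The bound
\eqref{eq:small} is \eqref{eq:budget}. By \eqref{eq:mahler},
\[
\log\mathsf M(Q)\le H/s\ll\log^{-7}n .
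\]
Theorem \ref{thm:dob}, applied to each irreducible factor, gives the stated form
of $Q$.
\end{proof}

\subsection{Cyclotomic factors}
Write $Q=x^aQ_0$ with $Q_0(0)\ne0$, and let $d=\deg Q_0$. Count the irreducible
factors $\Phi_q$ of $Q_0$ with multiplicity. Let $\nu$ be their number, and let
$b$ be the total degree of those with $q\le\log n$. Thus $\nu,b\le d\le h$.

\begin{claim}\label{claim:sigma}
For an absolute constant $C_0\ge1$ we have $\tau_2(Q\cP_s)\ge\sigma\sqrt m$, where
\[
\sigma:=C_0^{-h}\Big(\frac m{hn}\Big)^{\nu}n^{-(1/4-\eps)b}\le1 .
\]
\end{claim}

\begin{proof}
We construct a multiple of $Q$ that vanishes at $\bar z$ and is not too small at
$z$. Let $D=\lfloor m/(12h)\rfloor$, so that $D\ge m/(24h)\gg\log^7n$. Let
$\Omega$ be the multiset consisting of $\bar z$ and the $d$ roots of $Q_0$. For
each $\omega\in\Omega$ there is an integer $1\le k_\omega\le D$ with
\begin{equation}\label{eq:power}
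|z^{k_\omega}-\omega^{k_\omega}|\gg\min(1,D|z-\omega|).
\end{equation}
To see this, write $z/\omega=e^u$ with $|\Im u|\le\pi$, and note that
$D|\Re u|\le1$. If $D|\Im u|\le\pi$, take $k_\omega=D$ and use
$|e^{Du}-1|\gg D|u|$. Otherwise take $k_\omega\le D$ with
$k_\omega|\Im u|\in[\pi/2,\pi]$, so that $|e^{k_\omega u}-1|\ge1$.

The polynomial
\[
B(x):=x^a\prod_{\omega\in\Omega}(x^{k_\omega}-\omega^{k_\omega})
\]
is divisible by $Q$ in $\C[x]$. It satisfies $B(\bar z)=0$,
$\|B\|_1\le3^{h+1}$ and $\deg B\le(h+1)D\le m/6$.

To bound $|B(z)|$ from below, consider a factor $\Phi_q$ of $Q_0$. We have
$\varphi(q)\le H$. The elementary bounds $q\le2\varphi(q)^2$ and
$q/\varphi(q)\le1+\log_2q$ then show that $q\le n$ and $q/\varphi(q)\le D$. List
the roots of $\Phi_q$ as $\omega_1,\omega_2,\dots$ by increasing distance from
$z$. Smoothness gives
\[
\min(1,D|z-\omega_1|)\ge\frac m{24hn}\,nr_q .
\]
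For $i\ge2$ the angle between $z$ and $\omega_i$ is at least $\pi(i-1)/q$. Hence
$|z-\omega_i|\ge(i-1)/q$, and
\[
\prod_{i=2}^{\varphi(q)}\min(1,D|z-\omega_i|)
\ge\prod_{i=2}^{\varphi(q)}\frac{i-1}{\varphi(q)}\ge e^{-\varphi(q)} .
\]
Also $D|z-\bar z|\ge1/h\ge2^{-h}$, because $|\Im z|\ge n^{-1+\eps}$. Multiplying
these bounds and using \eqref{eq:power}, we get
\begin{equation}\label{eq:B}
\frac{|B(z)|}{\|B\|_1}\ge C^{-h}\Big(\frac m{hn}\Big)^{\nu}n^{-(1/4-\eps)b}.
\end{equation}

Now let $|w|=1$, and let $y$ be the orthogonal projection of
$(\Re(wz^k))_{0\le k<m}$ onto the span of $Q\cP_s$, for the standard inner
product. The minimum of $\|y\|$ over such $w$ is $\tau_2(Q\cP_s)$. Every $P$ in
the complex span of $Q\cP_s$ satisfies
\[
\sum_kP_ky_k=\tfrac12\big(wP(z)+\bar wP(\bar z)\big).
\]
Apply this to $P=x^iB$ for $0\le i<s-\deg B$. There are at least $m/6$ such $i$,
and each gives $|\sum_kB_ky_{k+i}|\ge|B(z)|/4$. Young's convolution inequality
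yields $\|B\|_1\|y\|\ge\sqrt{m/6}\,|B(z)|/4$. The claim follows from
\eqref{eq:B}.
\end{proof}

\subsection{Conclusion of the proof}
By Claim \ref{claim:sigma} and \eqref{eq:singular},
\[
\dets(Q\cP_s)\ge\sigma^2\det(Q_0\cP_s)\,(1+T^2m).
\]
We show that
\begin{equation}\label{eq:goal}
\sigma^2\det(Q_0\cP_s)\ge(e^4C_0)^{-2h}.
\end{equation}
This contradicts \eqref{eq:small} for $\kappa=9+2\log C_0$, a choice that is
allowed because $C_0$ does not depend on $\kappa$.

If $d=0$, then $\nu=b=0$ and \eqref{eq:goal} is clear. Otherwise let $J$ be the
largest multiplicity of a root of $Q_0$.

\smallskip\noindent
\emph{Case 1: $h<n^{\eps/2}$.} Lemma \ref{lem:toeplitz}(a) applies. Since
$\nu,b\le d\le h$ and $s\ge m/3$,
\[
\sigma^4\det(Q_0\cP_s)^2\ge
C_0^{-4h}\Big(\frac{m^5}{n^5}\cdot\frac{n^{4\eps}}{36h^7}\Big)^d\ge C_0^{-4h}.
\]

\smallskip\noindent
\emph{Case 2: $J\le h/\log^3n$.} At most $h/\log n$ factors have
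$\varphi(q)>\log n$. The others have $q\le2\log^2n$, so there are at most
$2J\log^2n$ of them. Thus $\nu\le3h/\log n$. Similarly
$b\le J\log^2n\le h/\log n$. As $m/(hn)\ge1/n$, we obtain
$\sigma\ge(e^4C_0)^{-h}$. This suffices, since $\det(Q_0\cP_s)\ge1$.

\smallskip\noindent
\emph{Case 3: $h\ge n^{\eps/2}$ and $J>h/\log^3n$.} Take
$\ell=\lceil32h/\eps\rceil$. Since $h\le7n/\log^{10}n$, for large $n$ we have
\[
\ell\le\frac s{2\log^6n}\le\frac{sJ^2}{2d^2},\qquad
\frac{J^4}{4d^2\ell}\ge\frac{h^2}{4\ell\log^{12}n}\ge n^{\eps/4}.
\]
Lemma \ref{lem:toeplitz}(b) gives $\det(Q_0\cP_s)\ge n^{4h}$, while
$\sigma\ge C_0^{-h}n^{-2h}$.

\smallskip
This proves \eqref{eq:goal} in all cases, and with it Proposition
\ref{prop:lattice}. \qed

\section{Proof of Proposition \ref{prop:fourier}}\label{sec:fourier}

Define the real-linear map $A:\C\to\R^m$ by $Aw=(\Re(wz^k))_{0\le k<m}$. Since
$|z^2-1|\ge|\Im z|\ge n^{-1+\eps}$, we have $\sum_{k<m}z^{2k}=o(m)$. Therefore
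\begin{equation}\label{eq:Aw}
\|Aw\|^2=\frac{|w|^2}2\sum_{k<m}|z|^{2k}
+\frac12\Re\Big(w^2\sum_{k<m}z^{2k}\Big)\ge\frac m8|w|^2 .
\end{equation}
The Gram matrix of $\|\cdot\|_*$ on $\cP_m$ is $\mathrm{Id}+T^2AA^{\mathsf T}$.
Completing the square, the dual norm is given by
\[
\|v\|_\vee^2:=v^{\mathsf T}(\mathrm{Id}+T^2AA^{\mathsf T})^{-1}v
=\min_{w\in\C}\big(\|v-Aw\|^2+T^{-2}|w|^2\big).
\]

\begin{lemma}\label{lem:theta}
Fix $c_1>0$. If $\beta\ge c_1\log^3n$ and $n$ is large, then
\[
\sum_{v\in\Z^m\setminus\{0\}}e^{-\beta\|v\|_\vee^2}\le e^{-\beta/(2\Delta^2)}.
\]
\end{lemma}

\begin{proof}
A primitive sublattice of $(\Z^m,\|\cdot\|_\vee)$ of rank $r$ is the annihilator
of a primitive $U\subset\cP_m$ of rank $m-r$. Its covolume is
$\dets U/\dets\cP_m$, which is at least $\Delta^{-r}$ by Proposition
\ref{prop:lattice}. The same bound follows for all sublattices of rank $r$.

The case $r=1$ gives $\|v\|_\vee\ge1/\Delta$ for $v\ne0$. Theorem \ref{thm:RM},
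applied with the norm $\Delta\|\cdot\|_\vee$, gives
$\sum_{v\ne0}e^{-\beta\|v\|_\vee^2/2}\le1/2$, because
$\beta/2\ge100\pi\Delta^2(\log m+2)^2$. The two bounds together prove the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fourier}]
Let $\tilde\xi=\xi_0-\xi_1$ and $p=\bP(|\tilde\xi|\ge1)$. Then $p>0$, since
$\bE\tilde\xi^2=2$. Let $\zeta$ have the law of $\tilde\xi$ conditioned on
$|\tilde\xi|\ge1$. For real $t$,
\[
|\bE\,e(t\xi_0)|^2=\bE\cos(2\pi t\tilde\xi)\le1-8p\,\bE\tn{\zeta t}^2 .
\]
The coefficient of $\xi_k$ in $\Re(wX_I+w'Y_I)$ is $\Re(wz^k)+O_L(n^{-1/2})$. We
use $\tn{t+t'}^2\ge\frac12\tn t^2-t'^2$ and Jensen's inequality to get
\[
|\Psi_I(w,w')|\ll_L\bE\exp\Big(-2p\sum_{k\in I}\tn{\Re(\zeta wz^k)}^2\Big).
\]

The interval $I$ contains $R=\lfloor|I|/m\rfloor$ disjoint intervals of length
$m$, with initial points $k_1,\dots,k_R$. Put $\beta=2pR$. Then $\beta$ has order
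$\log^3n$ and $\beta m\gg n$. By the inequality of arithmetic and geometric means,
\[
|\Psi_I(w,w')|\ll_L\frac1R\sum_{i=1}^R
\bE\exp\Big(-\beta\dist\big(A(\zeta z^{k_i}w),\Z^m\big)^2\Big).
\]
The factors $|\zeta z^{k_i}|$ are bounded above and below by positive constants.
After a change of variables, it is enough to bound
\[
\sum_{v\in\Z^m}\int_{cM/\sqrt n\le|w|\le CT^{1/2}}e^{-\beta\|v-Aw\|^2}\,dw .
\]
By \eqref{eq:Aw}, the term $v=0$ is $O(n^{-1}e^{-c'M^2})$ for some $c'>0$.

For $v\ne0$, note that $\beta T^{-2}|w|^2\le1$ on the domain of integration. The
quadratic function $\|v-Aw\|^2+T^{-2}|w|^2$ has minimum $\|v\|_\vee^2$, and its
quadratic part is at least $m|w|^2/8$. The term indexed by $v$ is therefore at
most
\[
e\int_\C e^{-\beta(\|v-Aw\|^2+T^{-2}|w|^2)}\,dw
\le\frac{8\pi e}{\beta m}\,e^{-\beta\|v\|_\vee^2}.
\]
By Lemma \ref{lem:theta}, these terms sum to $O(n^{-1}e^{-c\log^3n})$.
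\end{proof}

\section{Proof of Proposition \ref{prop:local}}\label{sec:local}

We have $(X/\sqrt n,Y)=n^{-1/2}\sum_k\xi_kz^k(1,k/n)$. For $i=0,1,2$,
\[
\frac1n\sum_{k=0}^n(k/n)^i|z|^{2k}\to\mu_i(\rho),\qquad
\Big|\frac1n\sum_{k=0}^n(k/n)^iz^{2k}\Big|\ll\frac1{n|z^2-1|}\le n^{-\eps},
\]
where the second bound follows by partial summation. By Lindeberg's theorem,
$(X/\sqrt n,Y)$ converges in law to the Gaussian vector with density $p_\rho$.
Let $\Psi_\infty$ be its characteristic function and let
$\Psi=\Psi_{\{0,\dots,n\}}$. Then $\Psi(v/\sqrt n,w')\to\Psi_\infty(v,w')$
locally uniformly.

\begin{proof}[Proof of part (a)]
We use the classical method of band-limited test functions
\cite[Chapter 10]{Bre}. Let $\psi$ be a continuous integrable function on $\C^2$
whose Fourier transform has compact support. Fourier inversion gives
\[
\int\psi\,d\cM_n=\iint\widehat\psi(\eta v/\sqrt n,w')\,\Psi(v/\sqrt n,w')\,dv\,dw'.
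\]
On the support of the integrand, $w'$ is bounded and $|v|/\sqrt n\le T^{1/2}$,
because $1/\eta\le T^{1/3}$. By Proposition \ref{prop:fourier}, the region
$|v|\ge M$ contributes $O_\psi(e^{-cM^2})+o(1)$. Letting $n\to\infty$ and then
$M\to\infty$, we obtain
\begin{equation}\label{eq:test}
\int\psi\,d\cM_n\to\iint\widehat\psi(0,w')\Psi_\infty(v,w')\,dv\,dw'
=\iint\psi(u,y)\,p_\rho(0,y)\,du\,dy
\end{equation}
when $a=0$. For general $a$, the integrand in the inversion formula has the
additional unimodular factor $e(-\Re(va/\sqrt n))$. This factor converges locally
uniformly to $e(-\Re(va_0))$, so the same argument gives the limit
$\iint\psi(u,y)p_\rho(a_0,y)\,du\,dy$.

Let $\psi_0$ be the product of $t^{-2}(\sin^2t+\sin^2(\sqrt2\,t))$ over the four
real coordinates $t$. It is continuous, strictly positive and integrable, and its
Fourier transform has compact support. Apply the convergence just proved to
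$\psi_0$ times an arbitrary character of $\R^4$. L\'evy's continuity theorem shows
that the finite measures $\psi_0\cM_n$ converge weakly to
$\psi_0\,p_\rho(a_0,y)\,du\,dy$. Since $\psi_0>0$, part (a) follows.
\end{proof}

\begin{proof}[Proof of part (b)]
Let $|I|\ge n/2$ and $\eta'\ge\delta_n$. Esseen's concentration inequality
\cite[Lemma 7.17]{TVbook} and Proposition \ref{prop:fourier} with $M=0$ give
\begin{equation}\label{eq:smallball}
\sup_{a'\in\C}\bP(|X_I-a'|\le\eta')
\ll\eta'^2\int_{|w|\le1/\eta'}|\Psi_I(w,0)|\,dw\ll\frac{\eta'^2}n .
\end{equation}
Split $\{0,\dots,n\}$ into two intervals $I_1,I_2$, each with at least $n/2$
elements. Suppose that $|X-a|\le\eta(|Y|+1)$ and $r<|Y|\le r+1$ for an integer
$r\ge M$. Then $|X-a|\le\eta(r+2)$, and $|Y_{I_i}|>r/2$ for some $i$. By
Hoeffding's inequality, the last event has probability $O(e^{-cr^2})$. Condition
on the coefficients in $I_i$ and apply \eqref{eq:smallball} to the other
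interval. The quantity in (b) is then
$O\big(\sum_{r\ge M}(r+2)^2e^{-cr^2}\big)$, as required.
\end{proof}

\section{Extensions}\label{sec:ext}

The assumption that the mean is zero matters only near $z=1$. The following
statement covers the polynomials with coefficients $0,1$, whose roots were
studied by Odlyzko and Poonen \cite{OP}.

\begin{proposition}
Theorem \ref{thm:main} holds for every bounded, non-constant real $\xi_0$,
provided that in addition $|z-1|\ge n^{-1/2+\eps}$.
\end{proposition}

\begin{proof}
Normalize the variance to be one. Let $G=\bE f$, and define $X,Y$ from $f-G$. By
partial summation, $G(z)=O(1/|z-1|)=o(\sqrt n)$ and
$G'(z)=O(n/|z-1|)=o(n^{3/2})$. Hence \eqref{eq:sandwich} holds with $X$ replaced
by $X+G(z)$ and with $Cn^{-1/2}$ replaced by a deterministic $o(1)$. We conclude
as before, using Proposition \ref{prop:local} with $a=-G(z)$ and $a_0=0$.
\end{proof}

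\appendix

\section{Proof of Lemma \ref{lem:toeplitz}}\label{app:toeplitz}

Let $\omega_1,\dots,\omega_d$ be the roots of $Q$, let $p_k=\sum_i\omega_i^k$,
and let $S_\lambda$ be the Schur polynomial of the partition $\lambda$ evaluated
at these roots. We use the dual Jacobi--Trudi and Cauchy identities
\cite[Sections I.3 and I.4]{Mac}.

Consider the $s\times(s+d)$ matrix with rows $Q,xQ,\dots,x^{s-1}Q$. By the first
identity, its maximal minors are the numbers $\pm S_\lambda$, where $\lambda$ has
at most $d$ parts, each at most $s$. The Cauchy--Binet formula gives
\[
\det(Q\cP_s)^2=\sum_{\lambda_1\le s}|S_\lambda|^2,
\]
a case of Gessel's identity \cite{Ges}. Hence, with
$\alpha_N=\sum_{|\lambda|=N}|S_\lambda|^2$,
\begin{equation}\label{eq:gessel}
\det(Q\cP_s)^2\ge\sum_{N\le s}\alpha_N .
\end{equation}
By Cauchy's identity, for $0\le t<1$,
\begin{equation}\label{eq:cauchy}
Z(t):=\sum_{N\ge0}\alpha_Nt^N=\prod_{i,j}\frac1{|1-t\omega_i\bar\omega_j|}
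=\exp\Big(\sum_{k\ge1}\frac{|p_k|^2t^k}k\Big).
\end{equation}

\begin{proof}[Proof of part (a)]
Take $t=1-2d^2/s$ and $t_0=1-1/(2d)$, so that $t_0\le t$. We have
\[
\frac1{Z(t)}\sum_NN\alpha_Nt^N=\sum_{k\ge1}|p_k|^2t^k\le\frac{d^2}{1-t}=\frac s2 .
\]
Markov's inequality and \eqref{eq:gessel} give $\det(Q\cP_s)^2\ge Z(t)/2$.

For $|u|=1$ we have $|1-tu|^2=(1-t)^2+t|1-u|^2$, and so
$|1-t_0u|^2\ge t_0|1-tu|^2$. Use this for the factors with $i\ne j$ in
\eqref{eq:cauchy}. Since $Z(t_0)\ge1$ and $t_0^d\ge1/2$,
\[
Z(t)\ge\frac{Z(t)}{Z(t_0)}\ge t_0^{d^2/2}\Big(\frac{1-t_0}{1-t}\Big)^d
\ge2^{-d/2}\Big(\frac s{4d^3}\Big)^d .
\]
As $8\sqrt2<12$, part (a) follows.
\end{proof}

\begin{proof}[Proof of part (b)]
Let $N=\lceil2d^2/J^2\rceil\ge2$. The Fej\'er kernel
$F_N(u)=\sum_{|k|<N}(1-|k|/N)u^k$ is nonnegative on the unit circle, and
$F_N(1)=N$. Hence
\[
NJ^2\le\sum_{i,j}F_N(\omega_i\bar\omega_j)
=\sum_{|k|<N}\Big(1-\frac{|k|}N\Big)|p_k|^2
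\le d^2+N\max_{1\le k<N}|p_k|^2 .
\]
So $|p_k|^2\ge J^2/2$ for some $1\le k\le2d^2/J^2$. Then $k\ell\le s$, and
\eqref{eq:cauchy} gives
\[
\alpha_{k\ell}\ge\frac1{\ell!}\Big(\frac{|p_k|^2}k\Big)^\ell
\ge\Big(\frac{J^4}{4d^2\ell}\Big)^\ell .
\]
Now apply \eqref{eq:gessel}.
\end{proof}

\section{Proof of Proposition \ref{prop:hole}}

Put $\tau=\eps/\varphi(q)$. By Hoeffding's inequality, outside an event of
probability at most $\exp(-n^\tau)$ we have $|f'(\omega)|\le n^{3/2+\tau}$, and
$|f(\omega')|\le n^{1/2+\tau}$ for every conjugate $\omega'$ of $\omega$. On
$\bD(\omega,n^{-3/2})$ we have $|f''|\ll n^3$, and hence $|f'|\le2n^{3/2+\tau}$.
This disc contains the one in the statement, since $\varphi(q)\ge2$.

If $f(\omega)\ne0$, then it is an algebraic integer whose norm has absolute value
at least $1$. As $|f(\bar\omega)|=|f(\omega)|$, we get
\[
|f(\omega)|\ge n^{-(1/2+\tau)(\varphi(q)/2-1)} .
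\]
A root in $\bD(\omega,n^{-3/2})$ is therefore at distance at least
\[
\frac{|f(\omega)|}{2n^{3/2+\tau}}\ge\tfrac12\,n^{-1-\varphi(q)/4-\eps/2}
\]
from $\omega$. This proves the first statement.

For the second, every Littlewood polynomial of degree $n$ reduces modulo $2$ to
$1+x+\dots+x^n$. If $\gcd(n+1,2q)=1$, this polynomial is coprime to $x^q-1$ over
$\mathbb F_2$. So $\Phi_q$ divides no Littlewood polynomial of degree $n$. \qed

\end{document}
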